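\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}

\title{Planar Central Configurations with Arbitrary Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the degeneracies of finite multiplicity that occur for planar central configurations of the Newtonian $n$-body problem with positive masses. We prove that every critical point of finite Milnor number occurs, up to adding a nondegenerate quadratic form, for all sufficiently large $n$. Moreover, the masses unfold it versally. In particular, every catastrophe of finite codimension appears as a bifurcation of relative equilibria.
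\end{abstract}

\section{Introduction}

Planar central configurations are the arrangements of point masses that can rotate rigidly under Newtonian gravitation. They are the critical points of a function that depends on the masses. In 1918, Chazy postulated that these critical points are always nondegenerate~\cite{Chazy}. Palmore found a counterexample with four bodies~\cite{Palmore}; see \cite{ACS,AK} for the history.

This leaves the problem of deciding which degeneracies do occur. They govern the bifurcations of central configurations as the masses vary. They are also the local side of Smale's sixth problem~\cite{Smale}, which asks whether there are finitely many planar central configurations for every choice of positive masses.

We solve this problem for degeneracies of finite multiplicity. Newton's law, planarity and positivity of the masses together impose no restriction on them.

\subsection{Main results}

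For masses $m\in\RR_{>0}^n$ and distinct positions $z_1,\dots,z_n\in\CC$, we put
\begin{equation}\label{eq:F}
F_m(z):=\sum_{i<j}\frac{m_im_j}{|z_i-z_j|}+\frac{\lambda}{2}\sum_i m_i|z_i|^2 .
\end{equation}
Here $\lambda>0$ is fixed. Changing $\lambda$ only rescales $z$ and $F_m$. We regard $F_m$ as a function on the manifold $\cM_n$ of configurations modulo rotations about the origin. Its critical points are the \emph{planar central configurations}, one for each class under orientation-preserving similarities.

Let $f\colon(\RR^k,0)\to(\RR,0)$ be a smooth germ with a critical point at $0$. Its \emph{Milnor algebra} is the ring of germs modulo the partial derivatives of $f$, and the dimension of that algebra is its \emph{Milnor number}. A central configuration has \emph{type} $f$ if, in suitable local coordinates $(y,w)$ on $\cM_n$ centered at it,
$$F_m=\text{constant}+f(y)+\textstyle\sum_j\pm w_j^2 .$$
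The masses \emph{unfold it versally} if every deformation of this germ is induced from the family $(F_m)_m$, up to coordinate changes and additive constants depending on the parameters.

\begin{thm}\label{thm:main}
Let $f$ be a critical germ of finite Milnor number. For every sufficiently large $n$, there are $n$ positive masses with a planar central configuration of type $f$ which the masses unfold versally.
\end{thm}

The same holds for the $n$-body problem in $\RR^3$; see Remark~\ref{rem:space}.

We deduce Theorem~\ref{thm:main} from a statement about jets. Consider a smooth family of functions $F(y,w,\alpha)$ with parameter $\alpha$. Near a point where $\partial_wF=0$ and $\partial_w^2F$ is invertible, the equation $\partial_wF=0$ has a unique solution $w(y,\alpha)$. We then say that $w$ can be \emph{eliminated}, and we call
$$\bar F(y,\alpha):=F(y,w(y,\alpha),\alpha)$$
the \emph{reduced family}. Let $J(\alpha)$ be the Taylor polynomial of degree $d$ of $\bar F(\cdot,\alpha)$ at $y=0$, without its constant term. We call a family \emph{$(k,d)$-universal} if there is such an elimination, in some local coordinates with $y\in\RR^k$, for which $J$ vanishes at some $\alpha_0$ and is a submersion there.

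\begin{thm}\label{thm:jets}
Let $k\geq1$ and $d\geq2$. For every sufficiently large $n$, the family $(F_m)_{m\in\RR^n_{>0}}$ on $\cM_n$ is $(k,d)$-universal.
\end{thm}

The \emph{critical groups} of an isolated critical point $z$ of $F_m$ are the local homology groups at $z$ of the set $\{F_m\leq F_m(z)\}$.

\begin{cor}\label{cor:main}
The following hold for planar central configurations with positive masses.
\begin{enumerate}
\item A finite-dimensional real algebra is the local algebra of the equations $dF_m=0$ at some central configuration if and only if it is a Milnor algebra.
\item For all $k\geq 1$ and $d\geq2$, some central configuration lies on a $k$-dimensional submanifold of $\cM_n$, with coordinates $y$ centered at it, along which $dF_m=O(|y|^d)$.
\item The reduced integral homology of any finite simplicial complex is, up to a shift of degree, a direct summand of the critical groups of some isolated central configuration.
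\end{enumerate}
\end{cor}

\begin{proof}
Adding a nondegenerate quadratic form does not change the Milnor algebra, so Theorem~\ref{thm:main} gives (1). For (2), we take the graph of $w(\cdot,\alpha_0)$ in Theorem~\ref{thm:jets}.

For (3), we embed the complex in an open hemisphere of some sphere $S^{k-1}$, with a regular neighborhood $Z$ that has smooth boundary. We write $Z\cup(-Z)=\{h\leq0\}$, where $h$ is an even smooth function with regular value $0$. We approximate $h$ in the $C^1$ topology by a homogeneous polynomial $f$ of even degree. After a small perturbation, $f$ has finite Milnor number. The set $\{f\leq0\}\subset\RR^k$ is a cone over two disjoint copies of $Z$, so the critical groups of $f$ are $\tilde H_{*-1}(Z\sqcup Z)$. Adding a nondegenerate quadratic form shifts them by its index~\cite{GM}. Now we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}\label{rem:earlier}
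The degenerate examples with positive masses that we know from the literature have few bodies or lie in symmetric families. Palmore's example is an equilateral triangle with a fourth mass at its center. Meyer and Schmidt~\cite{MS} analyzed the bifurcations of regular polygons with a central mass. Theorem~\ref{thm:main} is a universality statement in the sense of Vakil's Murphy's law~\cite{Vakil}.

Finiteness is known for four bodies~\cite{HM}, and for five bodies with generic masses~\cite{AK}. Recent preprints treat all positive masses for five bodies \cite{CT,LL5,Tomar}, and generic masses for every $n$~\cite{LL}. With one negative mass there is a continuum of central configurations~\cite{Roberts}. We do not decide Smale's problem, since we realize germs of infinite Milnor number only up to finite order. Corollary~\ref{cor:main}(2) shows that no obstruction of bounded order rules out a continuum for all $n$.
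\end{rem}

\begin{rem}\label{rem:methods}
Our configurations consist of a nearly regular polygon, a small body near its center, and much lighter satellites around that body. The continuation of configurations with small masses follows Xia~\cite{Xia} and Moeckel~\cite{Mo97}. The limiting interaction between satellites is due to Hall~\cite{Hall}; see also \cite{CLN,Mo94}. The Fourier decomposition of the Hessian of a polygon is classical, see \cite{MS,MoSi}. Transferring a degeneracy from a limiting model by transversality is a method of Colin de Verdi\`ere~\cite{CdV}. The new points are that the masses of the polygon control the potential felt by the satellites to any order, and that satellites in such a potential form a universal family.
\end{rem}

In Section~\ref{sec:universal} we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:jets}. Sections \ref{sec:satellites} and~\ref{sec:polygon} treat the satellites and the polygon, and Section~\ref{sec:proof} combines them.

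\section{Universal families}\label{sec:universal}

We first record that universality survives the operations used later. Throughout, we use that the first derivatives of a reduced family $\bar F$, with respect to $y$ or $\alpha$, are those of $F$ evaluated at $w=w(y,\alpha)$.

\begin{lemma}\label{lem:stable}
Let $F$ be a $(k,d)$-universal family. Then the following families are $(k,d)$-universal as well:
\begin{enumerate}
\item a nonzero constant multiple of $F$ plus a function of the parameters;
\item a family from which $F$ is obtained by a smooth substitution of the parameters, or by eliminating variables;
\item a family that is sufficiently $C^\infty$-close to $F$ on a fixed neighborhood of the point in the definition. Its distinguished point can be taken close to that of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear, and the first case of (2) is the chain rule. For the second case, the Hessian of a reduced function is a Schur complement of the original Hessian. Hence two successive eliminations form a single elimination. In (3), the implicit function theorem shows that $w$ can still be eliminated, and that the new map $J$ is $C^1$-close to the old one. It therefore has a nearby zero at which it is a submersion.
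\end{proof}

We use two standard results~\cite[\S\S6 and 8]{AGV}. Let $f$ have Milnor number $\mu<\infty$. First, the ideal of partial derivatives of $f$ contains all monomials of degree $\mu$, and every germ with the same $(\mu+1)$-jet as $f$ is obtained from $f$ by a change of coordinates. Second, a deformation of $f$ is versal in our sense if its derivatives with respect to the parameters, together with $1$, span the Milnor algebra.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:jets} with $d=\mu+1$. The $d$-jet of $y\mapsto f(ty)$ tends to zero with $t$. So for small $t>0$ it equals $J(m)$ for a positive mass vector $m$ at which $J$ is a submersion. Up to a constant, the reduced function for these masses is then obtained from $f$ by a change of coordinates. Its derivatives with respect to the masses, together with $1$, span all $d$-jets and hence the Milnor algebra. Finally, by the Morse lemma with parameters, the family $F_m$ is in suitable coordinates the sum of the reduced family and a nondegenerate quadratic form in $w$.
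\end{proof}

\section{Satellites in an external potential}\label{sec:satellites}

In this section we construct a universal family for points on a circle. For $\theta\notin2\pi\mathbb{Z}$, we write
$$\phi(\theta):=\frac1{2|\sin(\theta/2)|},\qquad\psi(\theta):=\phi(\theta)-\cos\theta .$$
Let $\cT_L$ be the real vector space of functions $g(\theta)=\re\sum_{l=2}^Lg_le^{\ii l\theta}$ with $g_l\in\CC$. For distinct angles $\theta_1,\dots,\theta_K$ and $g\in\cT_L$, we define
$$\Psi_g(\theta):=\sum_{i<j}\psi(\theta_i-\theta_j)+\sum_ig(\theta_i).$$

\begin{prop}\label{prop:satellites}
For all $k\geq1$ and $d\geq2$, there are $K$ and $L$ such that the family $(\Psi_g)_{g\in\cT_L}$ is $(k,d)$-universal.
\end{prop}

The external potential $g$ affects only the diagonal of the Hessian. The main step is thus the following statement about symmetric matrices with a free diagonal.

\begin{lemma}\label{lem:matrix}
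For all $k\geq1$ and $d\geq2$, there are distinct angles $\theta^0_1,\dots,\theta^0_K$ and a real symmetric $K\times K$ matrix $H$ such that
\begin{enumerate}
\item $H_{ij}=\psi''(\theta^0_i-\theta^0_j)$ for $i\neq j$;
\item $\ker H$ has dimension $k$;
\item the $d$-th powers of the $K$ coordinate functions span all forms of degree $d$ on $\ker H$.
\end{enumerate}
\end{lemma}

We postpone its proof and derive the proposition from it.

\begin{proof}[Proof of Proposition~\ref{prop:satellites}]
We take $\theta^0$ and $H$ from Lemma~\ref{lem:matrix}. A real distribution that annihilates every $\cT_L$ is a trigonometric polynomial of degree at most one. If it has finite support, it is zero. Hence, for large $L$, the $d$-jets of $g\in\cT_L$ at $\theta^0_1,\dots,\theta^0_K$ can be prescribed freely.

We fix the first and second derivatives of $g$ at these points so that $\theta^0$ is a critical point of $\Psi_g$ with Hessian $-H$. We write $\theta=\theta^0+y+w$ with $y\in\ker H$ and $w\perp\ker H$, and we eliminate $w$. Then $w=O(|y|^2)$, and the reduced function has no terms of degree $1$ or $2$.

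For $1\leq e\leq d$, let $\gamma_{i,e}\in\cT_L$ have $d$-jet $(\theta-\theta_i^0)^e$ at $\theta_i^0$ and zero $d$-jet at the other points. At every $g$ with the derivatives just fixed, the derivative of the reduced function in the direction $\gamma_{i,e}$ is
\begin{equation}\label{eq:powers}
\sum_j\gamma_{i,e}(\theta^0_j+y_j+w_j)=y_i^e+O(|y|^{e+1}).
\end{equation}
By Lemma~\ref{lem:matrix}(3) and differentiation, the powers $y_i^e$ span all forms of degree $e$ on $\ker H$. So $J$ is a submersion at every such $g$.

For $e\geq3$, adding $t\gamma_{i,e}$ to $g$ preserves the fixed derivatives. Integrating \eqref{eq:powers} in $t$, we see that this changes the reduced function by $ty_i^e+O(|y|^{e+1})$. We can therefore cancel its terms of degrees $3,\dots,d$ one after another, and we arrive at a zero of $J$.
\end{proof}

To prove Lemma~\ref{lem:matrix}, we arrange the satellites in tight clusters. Each cluster has one soft motion, and the other clusters feel this motion as a multipole of our choice. The smallest instance shows the mechanism.

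\begin{exa}\label{ex:three}
We place one satellite at $x_1$, and two at $x_2$ and $x_2+\delta$. We assume that $\psi''(x_2-x_1)\neq0$, and we consider the displacements
$$\eta_1=(1,0,0),\qquad\eta_2=(0,\,\nu-\delta^{-1},\,\delta^{-1}).$$
As $\delta\to0$, we have
$$\eta_1^TH\eta_2\longrightarrow\nu\,\psi''(x_2-x_1)+\psi'''(x_2-x_1).$$
So the coupling of the two displacements can be given any value by the choice of $\nu$. We choose the last two diagonal entries of $H$ so that the lower right $2\times2$ block annihilates $(\nu-\delta^{-1},\delta^{-1})$. The other eigenvalue of that block has order $\delta^{-3}$. Eliminating this stiff direction has no effect on the coupling in the limit.
\end{exa}

For larger clusters we must check that all directions but one are stiff. Given real numbers $t_0<\dots<t_e$, let $D\in\RR^{e+1}$ be the vector of coefficients of the divided difference at these points, that is, $D_j=\prod_{i\neq j}(t_j-t_i)^{-1}$. Let $C(t)$ be the symmetric matrix with off-diagonal entries $|t_i-t_j|^{-3}$ whose diagonal is determined by $C(t)D=0$.

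\begin{lemma}\label{lem:cluster}
For every $e\geq0$, there are $t_0<\dots<t_e$ such that the principal submatrix of $C(t)$ on the indices $1,\dots,e$ is invertible.
\end{lemma}

\begin{proof}
For $e=0$ the submatrix is empty. Suppose that $t_0,\dots,t_{e-1}$ have the property, with vector $D'$ and matrix $C'$. We let $t_e=T\to\infty$. Then $D_j=D'_j/(t_j-T)$ for $j<e$, and $D_e\sim T^{-e}$. Hence the block of $C(t)$ on the indices $0,\dots,e-1$ tends to $C'$. The off-diagonal entries in the last row are $O(T^{-3})$. The last diagonal entry is
$$\frac1{D_e}\sum_{j<e}\frac{D'_j}{(T-t_j)^4}\sim\binom{e+2}{3}T^{-3},$$
because the sum is a divided difference of order $e-1$ of $t\mapsto(T-t)^{-4}$. So $T^3$ times the minor in question tends to $\binom{e+2}3$ times the corresponding minor of $C'$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
We choose linear forms $\ell_1,\dots,\ell_s$ on $\RR^k$ whose $d$-th powers span all forms of degree $d$. They embed $\RR^k$ in $\RR^s$. Let $X$ be a symmetric $s\times s$ matrix whose kernel is the image. We will realize $X$ as a Schur complement of $H$.

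We fix distinct points $x_1,\dots,x_s$ on the circle, and we look for distributions
$$\nu_a(f)=\sum_{p=0}^{e_a}\nu_{a,p}\frac{f^{(p)}(x_a)}{p!},\qquad\nu_{a,e_a}=1,$$
that satisfy
\begin{equation}\label{eq:coupling}
(\nu_a\otimes\nu_b)\big(\psi''(\theta-\theta')\big)=X_{ab}\qquad\text{for }b<a.
\end{equation}
Suppose that $\nu_1,\dots,\nu_{a-1}$ have been chosen, and let $\nu$ be a nonzero linear combination of them. The function $\theta\mapsto\nu(\psi''(\theta-\cdot))$ is analytic outside the support of $\nu$. At a point $x_b$ of the support, it has a pole of order $e_b+3$ from either side. So it cannot vanish to infinite order at $x_a$. It follows that, for large $e_a$, the left sides of \eqref{eq:coupling} for $b<a$ form a surjective affine function of $\nu_{a,0},\dots,\nu_{a,e_a-1}$. We thus solve \eqref{eq:coupling} by induction on $a$. The system is triangular, so its Jacobian with respect to the free coefficients $\nu_{a,p}$ is surjective at the solution.

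For each $a$, we take $t_{a,0},\dots,t_{a,e_a}$ from Lemma~\ref{lem:cluster}. For small $\delta>0$, the $a$-th cluster consists of the angles $\theta^0_{a,j}=x_a+\delta t_{a,j}$. Let $D_a^p$ be the coefficient vector of the divided difference at $t_{a,0},\dots,t_{a,p}$, extended by zeros, and put
$$\eta_a:=\sum_{p=0}^{e_a}\nu_{a,p}\,\delta^{-p}D_a^p .$$
As $\delta\to0$, we have $\sum_j\eta_{a,j}f(\theta^0_{a,j})\to\nu_a(f)$ for every $f$ that is smooth near $x_a$, and likewise for functions of two variables. Moreover, $\delta^{e_a}\eta_a\to D_a^{e_a}$, so no entry of $\eta_a$ on the $a$-th cluster vanishes.

The off-diagonal entries of $H$ are given by (1). We choose the diagonal so that the $a$-th diagonal block annihilates $\eta_a$. Then we add $\tau_a/\eta_{a,0}^2$ to the diagonal entry with index $(a,0)$, where $\tau_a$ is a further parameter.

We write the form $H$ in the basis that consists of the $\eta_a$ and the standard vectors with indices $(a,j)$, $j\geq1$. This gives a block matrix
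$$\begin{bmatrix}H_1&H_2\\H_2^T&H_3\end{bmatrix}.$$
The diagonal entries of $H_1$ are the $\tau_a$, and its other entries tend to the left sides of \eqref{eq:coupling}. The entries of $H_2$ are zero within a cluster and bounded between clusters. Since $\psi''(\theta)\sim2|\theta|^{-3}$ at zero, the matrix $\frac12\delta^3H_3$ tends to the direct sum of the invertible matrices in Lemma~\ref{lem:cluster}. Hence $H_2H_3^{-1}H_2^T=O(\delta^3)$.

These estimates also hold for the first derivatives with respect to the parameters $\nu_{a,p}$ and $\tau_a$. So the Schur complement $H_1-H_2H_3^{-1}H_2^T$, as a function of the parameters, converges locally in $C^1$ to a map that takes the value $X$ submersively. For small $\delta$, we can therefore choose the parameters so that it equals $X$ exactly.

Now $\ker H$ is isomorphic to $\ker X\cong\RR^k$. Under this isomorphism, the coordinate function with index $(a,0)$ becomes $\eta_{a,0}\ell_a$. This proves (2) and (3).
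\end{proof}

\section{The field of a regular polygon}\label{sec:polygon}

We will generate the potential $g$ with the masses of a polygon. The vertices move when their masses change, and this cancels the change in the field to leading order. In this section we show that the cancellation is not complete.

Let $\zeta=e^{2\pi\ii/N}$. We consider masses $M_j$ at the points $c_j=\zeta^je^{u_j+\ii v_j}$, for $j\in\mathbb{Z}/N$, and we remove the rotations by imposing $\sum_jv_j=0$. We define
\begin{align*}
P_l&:=\sum\phi(\theta)\cos l\theta, & Q_l&:=\sum\phi(\theta)^3(1-\cos l\theta),\\
S_l&:=-\sum\phi'(\theta)\sin l\theta, & B_l&:=\sum\phi''(\theta)(1-\cos l\theta),
\end{align*}
where the sums run over $\theta=2\pi j/N$ for $0<j<N$. From now on we take $\lambda=P_0/2$ in~\eqref{eq:F}.

\begin{prop}\label{prop:polygon}
Fix $L\geq2$. The following hold for all sufficiently large $N$.
\begin{enumerate}
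\item The regular polygon is a nondegenerate critical point of $F_{\one}$ on $\cM_N$. It thus continues analytically to a critical point $c(M)$ of $F_M$ for $M$ near $\one=(1,\dots,1)$.
\item Let $2\leq l\leq L$, and put $\beta_l(M):=\sum_jM_j|c_j(M)|^{-1}c_j(M)^{-l}$. There is a real number $R_l\neq0$ such that, for all $\sigma\in\CC$, the derivative of $\beta_l$ at $\one$ in the direction $\dot M_j=\re(\sigma\zeta^{lj})$ equals $\frac N2R_l\sigma$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:sums}
We have $Q_1=P_0/2$, and $Q_l\geq Q_2=P_0+P_1$ for $2\leq l\leq N-2$. As $N\to\infty$ with $l$ fixed, we have $P_0/N\to\infty$ and
$$P_0^{-1}(P_l,Q_l,S_l,B_l)\longrightarrow(1,\,l^2/2,\,l,\,l^2).$$
\end{lemma}

\begin{proof}
The identity $\phi^{-2}=2(1-\cos\theta)$ gives the values of $Q_1$ and $Q_2$. It also shows that the increments $q_l:=Q_{l+1}-Q_l$ satisfy $q_l-q_{l-1}=P_l$. Furthermore,
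$$P_l-P_{l+1}=\sum\sin\big((l+\tfrac12)\theta\big)=\cot\frac{(2l+1)\pi}{2N}\geq0\qquad\text{for }0\leq l\leq\frac{N-1}2 .$$
So the piecewise linear interpolation of $(q_l)$ is concave on $[0,(N-1)/2]$. It is positive at $0$, and it vanishes at $(N-1)/2$ because $Q_l=Q_{N-l}$. Hence it is nonnegative on this interval. This proves that $Q_l\geq Q_2$ in the stated range.

Comparison with the harmonic series gives $P_0/N\to\infty$. For fixed $l$, each of the four summands differs from the stated multiple of $\phi$ by a bounded function. This gives the limits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:polygon}]
Consider two vertices with coordinates $(u,v)$ and $(u',v')$ whose unperturbed angles differ by $\theta$. Their inverse distance is
$$e^{-(u+u')/2}\big(2\cosh(u-u')-2\cos(\theta+v-v')\big)^{-1/2}.$$
Up to second order, and with $\phi$ and its derivatives evaluated at $\theta$, this equals
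\begin{multline*}
\phi-\tfrac12\phi\,(u+u')+\phi'(v-v')+\tfrac18\phi\,(u+u')^2\\
-\tfrac12\phi'(u+u')(v-v')+\tfrac12\phi''(v-v')^2-\tfrac12\phi^3(u-u')^2 .
\end{multline*}
Each vertex also contributes $\frac\lambda2M_je^{2u_j}$ to $F_M$. The linear terms show that the regular polygon is critical for $M=\one$ and $\lambda=P_0/2$.

We linearize the equations $M_j^{-1}\partial_{u_j}F_M=M_j^{-1}\partial_{v_j}F_M=0$. They decouple into Fourier modes. On the mode $(\dot u_j,\dot v_j,\dot M_j)=(u,\ii v,\sigma)\zeta^{lj}$, they read
\begin{equation}\label{eq:linear}
\begin{bmatrix}A_l&-S_l/2\\-S_l/2&B_l\end{bmatrix}\begin{bmatrix}u\\v\end{bmatrix}
=\sigma\begin{bmatrix}P_l/2\\-S_l\end{bmatrix},
\qquad A_l:=\tfrac54P_0+\tfrac14P_l-Q_l .
\end{equation}

For $l=0$, the matrix is diagonal with entries $\frac32P_0$ and $0$, and its kernel is the rotation. For $l=\pm1$, its determinant divided by $P_0^2$ tends to $3/4$. For $2\leq l\leq N-2$ and large $N$, Lemma~\ref{lem:sums} gives $A_l\leq\frac12P_0-P_1<0$. Since $\phi''>0$, we also have $B_l>0$, so the determinant is negative. This proves (1).

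For (2), we may assume that $N>2L$. We have
$$\dot\beta_l=\sum_j\big(\dot M_j-(l+1)\dot u_j-\ii l\dot v_j\big)\zeta^{-lj}.$$
Only the mode $l$ contributes. So the asserted formula holds with $R_l=t-(l+1)u$, where $(u,v)$ solves \eqref{eq:linear} for $\sigma=1$, and $t:=1+lv$. In the unknowns $u$ and $t$, that system is
$$A_lu-\frac{S_l}{2l}t=\frac12\Big(P_l-\frac{S_l}l\Big),\qquad
-\frac{S_l}{2l}u+\frac{B_l}{l^2}t=\frac{B_l-lS_l}{l^2}.$$
Both right sides are Riemann sums of derivatives. The function $\phi\sin(l\theta)/l$ is smooth on $[0,2\pi]$, with values $1$ and $-1$ at the endpoints. The function $\phi'\cdot(1-\cos l\theta)$ is smooth there as well, with values $-l^2/2$ and $l^2/2$. Hence
\begin{align*}
P_l-\frac{S_l}l&=\sum\Big(\frac{\phi\sin l\theta}l\Big)'\sim-\frac N\pi,\\
B_l-lS_l&=\sum\big(\phi'\cdot(1-\cos l\theta)\big)'\sim\frac{l^2N}{2\pi}.
\end{align*}
By Lemma~\ref{lem:sums}, the vector $\frac{2\pi P_0}N(u,t)$ tends to the unique solution of
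$$(3-l^2)u_\infty-t_\infty=-2,\qquad-u_\infty+2t_\infty=2 .$$
This is $u_\infty=2/(2l^2-5)$ and $t_\infty=1+u_\infty/2$. We conclude that
$$R_l\sim\frac N{\pi P_0}\cdot\frac{l^2-l-3}{2l^2-5}.$$
The integer $l^2-l-3$ is odd, so $R_l\neq0$ for large $N$.
\end{proof}

\section{Proof of Theorem \ref{thm:jets}}\label{sec:proof}

We take $K$ and $L$ from Proposition~\ref{prop:satellites}, and we let $(\theta^0,g^0)$ be a point at which $\Psi$ is $(k,d)$-universal. We put $N=n-K-1$. We assume that $n$ is so large that $N\geq2L+3$ and Proposition~\ref{prop:polygon} applies.

The polygon and the quadratic term in \eqref{eq:F} produce the potential
$$W(z):=\frac\lambda2|z|^2+\sum_j\frac{M_j}{|z-c_j|}.$$
With $b_p:=4^{-p}\binom{2p}p$, we have near the origin
\begin{equation}\label{eq:multipole}
\frac1{|z-c_j|}=\frac1{|c_j|}\sum_{p,q\geq0}b_pb_q\Big(\frac z{c_j}\Big)^p\Big(\frac{\bar z}{\bar c_j}\Big)^q .
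\end{equation}
For the regular polygon with unit masses, this gives $W(z)=N+\kappa|z|^2+O(|z|^4)$ with $\kappa:=\lambda/2+N/4$.

We add a body of mass $m_0:=2\kappa\rho^3$ at a point $z_0$. We also add $K$ satellites of mass $\varepsilon m_0$ at the points $z_i=z_0+\rho\xi_i$, where $\xi_i=r_ie^{\ii\theta_i}$. For fixed $\rho>0$, the variables $(c,z_0,r,\theta)$ are local coordinates on $\cM_n$. The function \eqref{eq:F} becomes
\begin{multline*}
F=F_M(c)+m_0\Big(W(z_0)+\varepsilon\sum_iW(z_i)\Big)\\
+2\kappa m_0\varepsilon\rho^2\Big(\sum_i\frac1{|\xi_i|}+\varepsilon\sum_{i<j}\frac1{|\xi_i-\xi_j|}\Big).
\end{multline*}

For $2\leq l\leq L$ and $\gamma\in\CC$, let $\dot M^l(\gamma)$ be the direction in Proposition~\ref{prop:polygon}(2) along which $b_l\dot\beta_l=\kappa\gamma$. It depends $\RR$-linearly on $\gamma$.

\begin{lemma}\label{lem:reduction}
For $\theta$ near $\theta^0$, for $M$ near $\one$, and for small $\rho,\varepsilon>0$, the variables $(c,z_0,r)$ can be eliminated from $F$. The functions
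$$T_i(\theta,M,\rho,\varepsilon):=\frac{\partial_{\theta_i}\bar F}{2\kappa m_0\varepsilon\rho^2}$$
extend analytically to a neighborhood of $(\theta^0,\one,0,0)$, and they satisfy
\begin{align}
\partial_\varepsilon T_i(\theta,\one,0,0)&=\partial_{\theta_i}\Psi_0(\theta),\label{eq:T1}\\
T_i(\theta,\one,\rho,0)&=O(\rho^{N-2}),\label{eq:T2}\\
\partial_MT_i(\theta,\one,\rho,0)\cdot\dot M^l(\gamma)&=\rho^{l-2}\big(\partial_{\theta_i}\re(\gamma e^{\ii l\theta_i})+O(\rho)\big).\label{eq:T3}
\end{align}
\end{lemma}

The theorem follows from this lemma by a choice of scales.

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
For $g\in\cT_L$ near $g^0$, we set
\begin{equation}\label{eq:masses}
\varepsilon=\rho^{2L},\qquad M=\one+\sum_{l=2}^L\rho^{2L+2-l}\,\dot M^l(g_l).
\end{equation}
For small $\rho>0$ all masses are positive, and $M-\one=O(\rho^{L+2})$. We expand $T_i$ to first order in $M-\one$ and $\varepsilon$. The remainder is $O(\rho^{2L+4})$. The term \eqref{eq:T2} is $O(\rho^{2L+1})$, since $N\geq2L+3$. Hence \eqref{eq:T1} and \eqref{eq:T3} give
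$$\rho^{-2L}\,T_i=\partial_{\theta_i}\Psi_g(\theta)+O(\rho).$$
The left side is analytic in $(\theta,g,\rho)$, so this estimate also holds for all derivatives in $\theta$ and $g$.

Thus, after subtracting a function of $g$ and dividing by a positive constant, the family $\bar F$ tends to $\Psi$ in $C^\infty$ near $(\theta^0,g^0)$ as $\rho\to0$. By parts (1) and (3) of Lemma~\ref{lem:stable}, it is $(k,d)$-universal for every small $\rho>0$. It is obtained from $(F_m)_m$ by the substitution \eqref{eq:masses} and an elimination. By part (2), the family $(F_m)_m$ is $(k,d)$-universal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We define the plane vectors
\begin{align*}
\Gamma&:=\frac{\nabla W(z_0)+\varepsilon\sum_i\nabla W(z_i)}{1+K\varepsilon},\\
E_i&:=\frac{\nabla W(z_i)-\Gamma}{2\kappa\rho}+\nabla_{\xi_i}\Big(\frac1{|\xi_i|}+\varepsilon\sum_{j\neq i}\frac1{|\xi_i-\xi_j|}\Big).
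\end{align*}
They are analytic also at $\rho=0$, because $\nabla W(z_i)-\Gamma$ vanishes there. We have
\begin{equation}\label{eq:gradients}
\nabla_{z_0}F=m_0(1+K\varepsilon)\Gamma,\qquad
\nabla_{\xi_i}F=m_0\varepsilon\rho\,\Gamma+2\kappa m_0\varepsilon\rho^2E_i .
\end{equation}
We consider the analytic system
$$\partial_cF=0,\qquad\Gamma=0,\qquad\langle E_i,e^{\ii\theta_i}\rangle=0\quad(1\leq i\leq K)$$
in the unknowns $(c,z_0,r)$. For $(M,\rho,\varepsilon)=(\one,0,0)$, it is solved by the regular polygon, $z_0=0$ and $r_i=1$. Its Jacobian there is block triangular. The first diagonal block is the Hessian in Proposition~\ref{prop:polygon}(1), and the second is $2\kappa$ times the identity. The remaining ones are the derivative of $r_i-r_i^{-2}$ at $1$, which is $3$. So the system has a unique nearby solution, and it is analytic in $(\theta,M,\rho,\varepsilon)$.

For $\rho,\varepsilon>0$, the system is an invertible linear combination of the equations $\partial_cF=\nabla_{z_0}F=\partial_rF=0$, by~\eqref{eq:gradients}. Hence these variables can be eliminated. Moreover, $T_i=\langle E_i,\ii\xi_i\rangle$, which is analytic.

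For $M=\one$ and $\rho=0$, the polygon is regular and $z_0=0$. The first term of $E_i$ is then $\xi_i-\varepsilon(1+K\varepsilon)^{-1}\sum_j\xi_j$. Therefore
$$T_i=\varepsilon\,\partial_{\theta_i}\sum_{j\neq i}\Big(\frac1{|\xi_i-\xi_j|}-\frac{\langle\xi_i,\xi_j\rangle}{1+K\varepsilon}\Big),$$
where the derivative is taken with $r$ fixed. Since $r_j=1+O(\varepsilon)$, this proves~\eqref{eq:T1}.

For the rest of the proof we set $\varepsilon=0$. Then $c$ and $z_0$ depend only on $M$ and $\rho$, and $\nabla W(z_0)=0$. We expand
$$W(z_0+z)-W(z_0)=\sum_{p+q\geq2}W_{pq}(M,\rho)\,z^p\bar z^q .$$
The vector $E_i$ is the gradient at $\xi_i$ of
$$V(\xi):=\frac1{|\xi|}+\frac1{2\kappa}\sum_{p+q\geq2}W_{pq}\,\rho^{p+q-2}\xi^p\bar\xi^q .$$
So $T_i$ is the derivative with respect to $\theta_i$ of the critical value of $r\mapsto V(re^{\ii\theta_i})$.

The equations for $c$ and $z_0$, and the condition $\sum_jv_j=0$, are invariant under $(M_j,c_j,z_0)\mapsto(M_{j-1},\zeta c_{j-1},\zeta z_0)$. By uniqueness, a cyclic shift of the masses multiplies $z_0$ by $\zeta$ and $W_{pq}$ by $\zeta^{q-p}$. In particular, $W_{pq}(\one,\rho)=0$ unless $p\equiv q$ modulo $N$. For $M=\one$, the function $V$ is therefore radial up to $O(\rho^{N-2})$. This proves~\eqref{eq:T2}.

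Finally, we differentiate at $M=\one$ in the direction $\dot M^l(\gamma)$. The same symmetry shows that $\dot z_0=0$, since $l\not\equiv\pm1$ modulo $N$. It also shows that $\dot W_{pq}=0$ unless $p-q\equiv\pm l$. As $2l<N$, the only such pairs with $p+q\leq l$ are $(l,0)$ and $(0,l)$. For $\rho=0$, the polygon is $c(M)$, and \eqref{eq:multipole} gives $\dot W_{l0}=b_l\dot\beta_l=\kappa\gamma$. Hence
$$\dot V(\xi)=\rho^{l-2}\big(\re(\gamma\xi^l)+O(\rho)\big).$$
The derivative of the critical value is $\dot V$ evaluated at the critical radius, which is $1+O(\rho)$. This proves~\eqref{eq:T3}.
\end{proof}

\begin{rem}\label{rem:space}
For large $N$ and small $\rho$, the configurations that we constructed have the same type as central configurations in $\RR^3$ modulo rotations. Indeed, the function \eqref{eq:F} is even in the vector $h\in\RR^n$ of heights above the plane. After dividing its rows by the masses, the Hessian in $h$ is the operator
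$$h\longmapsto\Big(\lambda h_i+\sum_{j\neq i}\frac{m_j(h_j-h_i)}{|z_i-z_j|^3}\Big)_i ,$$
where the indices run over all $n$ bodies. As $\rho\to0$, it tends to a block triangular matrix. The block of the polygon has eigenvalues $\lambda-Q_l$, which vanish only for $l=\pm1$ by Lemma~\ref{lem:sums}. The central body contributes $\lambda-N>0$, and each satellite contributes $\lambda-N-2\kappa=-3N/2$. So the kernel has dimension at most two, and it consists of the infinitesimal rotations that tilt the plane. Modulo rotations, $h$ can thus be eliminated, and the reduced family is the planar one.
\end{rem}

\section{Example: the case $k=1$}

For singularities of corank one, a single satellite suffices. With $K=1$ we have $\Psi_g(\theta)=g(\theta)$. Let $L=p+1$, and consider the map
$$\cT_L\longrightarrow\RR^{2p},\qquad g\longmapsto\big(g'(0),\dots,g^{(2p)}(0)\big).$$
It splits into a block for the cosines and a block for the sines. Up to rescaling rows and columns, each block is the Vandermonde matrix of $2^2,\dots,(p+1)^2$. So the map is an isomorphism, and $\Psi$ is $(1,2p)$-universal at $g=0$.

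The proof in Section~\ref{sec:proof} now uses $n=N+2$ bodies, for any large $N$. There are $N$ masses arbitrarily close to $1$, near the vertices of a regular polygon. A mass $2\kappa\rho^3$ lies near the center, and a mass $2\kappa\rho^{2p+5}$ lies at distance about $\rho$ from it. Small changes of the first $N$ masses produce central configurations of each type $\pm y^{\mu+1}$ with $1\leq\mu\leq2p-1$, and they unfold them versally. For $p=3$, these include the fold, the cusp, the swallowtail and the butterfly.

\begin{thebibliography}{99}

\bibitem{ACS} A.~Albouy, H.~E.~Cabral, A.~A.~Santos, Some problems on the classical $n$-body problem, \emph{Celestial Mech. Dynam. Astronom.} 113 (2012), 369--375.

\bibitem{AK} A.~Albouy, V.~Kaloshin, Finiteness of central configurations of five bodies in the plane, \emph{Ann. of Math.} 176 (2012), 535--588.

\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \emph{Singularities of Differentiable Maps, Volume I}, Birkh\"auser, 1985.

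\bibitem{CLN} J.~Casasayas, J.~Llibre, A.~Nunes, Central configurations of the planar $1+n$ body problem, \emph{Celestial Mech. Dynam. Astronom.} 60 (1994), 273--288.

\bibitem{Chazy} J.~Chazy, Sur certaines trajectoires du probl\`eme des $n$ corps, \emph{Bull. Astron.} 35 (1918), 321--389.

\bibitem{CT} Z.~Chen, Z.~Tong, Finiteness of planar central configurations of five bodies for all positive masses: On Smale's sixth problem, arXiv:2610.16107.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Construction de laplaciens dont une partie finie du spectre est donn\'ee, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 599--615.

\bibitem{GM} D.~Gromoll, W.~Meyer, On differentiable functions with isolated critical points, \emph{Topology} 8 (1969), 361--369.

\bibitem{Hall} G.~R.~Hall, Central configurations in the planar $1+n$ body problem, preprint, Boston University, 1987.

\bibitem{HM} M.~Hampton, R.~Moeckel, Finiteness of relative equilibria of the four-body problem, \emph{Invent. Math.} 163 (2006), 289--312.

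\bibitem{LL5} K.~Liu, Y.~Liu, Finiteness of planar central configurations of five bodies with positive masses, arXiv:2610.28168.

\bibitem{LL} K.~Liu, Y.~Liu, Generic finiteness of planar central configurations in the Newtonian $N$-body problem, arXiv:2612.21783.

\bibitem{MS} K.~R.~Meyer, D.~S.~Schmidt, Bifurcations of relative equilibria in the $N$-body and Kirchhoff problems, \emph{SIAM J. Math. Anal.} 19 (1988), 1295--1313.

\bibitem{Mo94} R.~Moeckel, Linear stability of relative equilibria with a dominant mass, \emph{J. Dynam. Differential Equations} 6 (1994), 37--51.

\bibitem{Mo97} R.~Moeckel, Relative equilibria with clusters of small masses, \emph{J. Dynam. Differential Equations} 9 (1997), 507--533.

\bibitem{MoSi} R.~Moeckel, C.~Sim\'o, Bifurcation of spatial central configurations from planar ones, \emph{SIAM J. Math. Anal.} 26 (1995), 978--998.

\bibitem{Palmore} J.~I.~Palmore, Classifying relative equilibria II, \emph{Bull. Amer. Math. Soc.} 81 (1975), 489--491.

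\bibitem{Roberts} G.~E.~Roberts, A continuum of relative equilibria in the five-body problem, \emph{Phys. D} 127 (1999), 141--145.

\bibitem{Smale} S.~Smale, Mathematical problems for the next century, \emph{Math. Intelligencer} 20 (1998), no.~2, 7--15.

\bibitem{Tomar} T.~S.~Tomar, Smale's sixth problem for five bodies in the plane, with a proof formalized in Lean, arXiv:2610.13100.

\bibitem{Vakil} R.~Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, \emph{Invent. Math.} 164 (2006), 569--590.

\bibitem{Xia} Z.~Xia, Central configurations with many small masses, \emph{J. Differential Equations} 91 (1991), 168--179.

\end{thebibliography}

\end{document}
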